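\documentclass[11pt]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes}
\newcommand{\co}{\colon}
\newcommand{\inv}{^{-1}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
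\newcommand{\AC}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\DC}{\mathcal{D}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\GC}{\mathcal{G}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\IC}{\mathcal{I}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\OC}{\mathcal{O}}
\newcommand{\PC}{\mathcal{P}}
\newcommand{\RC}{\mathcal{R}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\VC}{\mathcal{V}}
\newcommand{\ZC}{\mathcal{Z}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\rs}{\mathrm{rs}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HOM}{HOM}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Br}{Br}
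\DeclareMathOperator{\Bim}{Bim}
\DeclareMathOperator{\Wak}{Wak}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\IHilb}{IHilb}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Gaitsgory's central complexes, their morphisms, and their flattenings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Elias attached a complex $\VC$ of extended affine Soergel bimodules to the standard representation of $GL_n$, and showed that it commutes with complexes concentrated in one degree. We prove that $\VC$ is central in the whole homotopy category, as a value of a fully faithful central functor which exists in every type. We compute all bigraded morphism spaces between central complexes, which proves his vanishing and parity conjectures. We also construct his conjectural flattening functor to finite type $A$. It sends $\VC$ to a central complex with the filtration and the endomorphisms predicted by Gorsky--Negu\c{t}--Rasmussen. On the other hand, we show that their monoidal functor from the flag Hilbert scheme cannot exist as stated.
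\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Hecke category and its center}

Let $G$ be a connected complex reductive group with simply connected derived subgroup, for instance $GL_n$. Its weight lattice and its Weyl group form an extended affine Weyl group $W_{\ext}$. The center of the Hecke algebra of $W_{\ext}$ is spanned by the characters of $G$.

Let $\DC$ be the category of Soergel bimodules for $W_{\ext}$, and let $\HC$ be its bounded homotopy category. One would like to lift the characters to a functor from $\Rep G$ to the Drinfeld center $\ZC(\HC)$, and then to understand the bigraded spaces
\[ \HOM(X,Y)=\bigoplus_{k,c\in\Z}\Hom(X,Y(k)[c]) \]
between the complexes so obtained. Here $(1)$ is the grading shift and $[1]$ is the homological shift. For perverse sheaves on the affine flag variety, such a functor is due to Gaitsgory \cite{Gai}.

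\subsection{Elias's complex}

For $G=GL_n$, Elias \cite{El} wrote down an explicit complex $\VC$ which should correspond to the standard representation $V$. His main theorems \cite[\S 9]{El} are that $\VC\ot(-)$ and $(-)\ot\VC$ are isomorphic as functors $\DC\to\HC$, and that $\VC\ot B_w$ is perverse when $w$ is the longest element of a finite parabolic subgroup. Achar and Rider \cite{AR} obtained the same complex from a nearby cycles functor for parity sheaves.

Several questions were left open in \cite[\S 1]{El}: whether $\VC$ commutes with all of $\HC$, whether it preserves perversity, and whether it belongs to a fully faithful functor on $\Rep G$. It was conjectured there that morphisms between central complexes vanish in negative homological degrees, and occur only in homological degrees of one parity. It was also conjectured that flattening of cylindrical braids lifts to a functor from $\HC$ to the finite Hecke category. Elias and Hogancamp \cite{EH} later gave a criterion for centrality in terms of negative Ext groups, and recorded that the flattening functor was still open.

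\subsection{What happens in this paper}

We answer these questions, and those which make sense outside type $A$ are answered in all types. The notation is recalled in \S\ref{sec:hecke}.

\begin{thm}\label{thm:A}
There is a braided monoidal functor $\GC\co\Rep G\to\ZC(\HC)$ with the following properties.
\begin{enumerate}
\item It is fully faithful to degree zero, and remains so as a functor to $\HC$.
\item Each $\GC(U)$ has a Wakimoto filtration lifting the weight filtration of $U$. Conversely, if $X$ has a Wakimoto filtration and $B_sX\cong XB_s$ for all $s\in S_{\fin}$, then $X\cong\GC(U)$ in $\HC$ for some $U$.
\item Tensoring with $\GC(U)$ preserves perverse complexes. If $U$ is irreducible of highest weight $\la$, then $\GC(U)B_{w_0}\cong B_{w_0t_\la}$.
\item For $G=GL_n$ one has $\GC(V)\cong\VC$. In particular, $\VC$ lies in $\ZC(\HC)$.
\end{enumerate}
\end{thm}

To describe the morphisms of other degrees, consider the reduced variety of tuples $(x,y,\bar x,\bar y)\in\fg^2\times\ft^2$ such that $[x,y]=0$ and $P(x,y)=P(\bar x,\bar y)$ for every $G$-invariant polynomial $P$. This is the isospectral commuting variety. Let $\fX$ be its normalization, and set
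\[ A=\C[\fX]/(\text{linear functions of }\bar y)=\bigoplus_{d,p\ge0}A_{d,p}, \]
where $d$ is the degree in $(x,\bar x)$ and $p$ is the degree in $(y,\bar y)$.

\begin{thm}\label{thm:B}
For $U,U'\in\Rep G$ and $d,p\ge0$ there is an isomorphism
\[ \Hom\big(\GC(U),\GC(U')(2d-2p)[2p]\big)\cong\Hom_G(U,A_{d,p}\ot U'), \]
and all other homogeneous pieces of $\HOM(\GC(U),\GC(U'))$ are zero. In particular, there are no morphisms of negative or odd homological degree.
\end{thm}

The last sentence proves conjectures (m) and (n) of \cite[\S 1.8]{El}.

\subsection{Connection to finite type $A$}

Let $G=GL_n$, and let $\HC_{\fin}\subset\HC$ be the homotopy category of Soergel bimodules for $S_n$. Let $\flat$ be the flattening homomorphism from cylindrical braids to ordinary braids \cite[\S 2.6]{El}. It sends the translations $y_1,\dots,y_n$ to the Jucys--Murphy braids, whose Rouquier complexes we call $J_1,\dots,J_n$; here $J_n=\one$. Let $\IHilb_n$ be the isospectral Hilbert scheme of $n$ points $(\bar x_i,\bar y_i)$ in $\C^2$, with its tautological bundle $\TC$.

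\begin{thm}\label{thm:C}
There is an exact monoidal functor $\flat\co\HC\to\HC_{\fin}$ which restricts to the identity of $\HC_{\fin}$ and satisfies $\flat(F_\be)\cong F_{\flat(\be)}$ for every cylindrical braid $\be$. Moreover:
\begin{enumerate}
\item $\flat\circ\GC$ is a braided monoidal functor $\Rep GL_n\to\ZC(\HC_{\fin})$.
\item The central complex $\EC=\flat(\VC)$ is filtered by $J_1,\dots,J_n$. It has commuting endomorphisms $\chi$ of degree $(2)$ and $\mu$ of degree $(-2)[2]$, compatible with the filtration, which act on $J_i$ by $x_i$ and $0$ respectively.
\item If $U$ is a polynomial representation and $U(\TC)$ is the associated bundle, then
\[ \HOM(\one,\flat\GC(U))\cong H^0(\IHilb_n,U(\TC))/(\bar y_1,\dots,\bar y_n), \]
where bidegree $(d,p)$ on the right corresponds to $(2d-2p)[2p]$ on the left.
\end{enumerate}
\end{thm}

After reversing the order of the strands, part (2) gives the complexes asked for in \cite[Conjecture 1.8]{GNR}. When $U$ is a power of the determinant, part (3) recovers the computation of Gorsky and Hogancamp \cite{GH} for powers of the full twist, in Hochschild degree zero.

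It is natural to ask next for the main conjecture of \cite{GNR}, which was the motivation for flattening $\VC$. It predicts a monoidal, fully faithful functor $\iota^*$ from the derived category of the dg flag Hilbert scheme to $\HC_{\fin}$, which preserves the gradings and has the full twists $\FT_k$ in its image. In this form the conjecture is false.

\begin{thm}\label{thm:D}
Let $n\ge2$. The triangulated subcategory of $\HC_{\fin}$ generated by the even grading shifts of $\one$ and $\FT_2$ contains complexes $K$ and $Y$ with $K\ot Y\not\cong Y\ot K$. Hence there is no exact functor $\iota^*$ as in \cite[Conjecture 1.1]{GNR}.
\end{thm}

The obstruction concerns the tensor product only. It does not contradict the formulas for link homology predicted in \cite{GNR}.

\subsection{The approach}

We embed $\HC$ in the derived category of equivariant coherent sheaves on the Steinberg variety, where tensoring with a representation is visibly central. This embedding (Theorem \ref{thm:Phi}) is a graded form of a known phenomenon, and we do not claim it as new; see Bezrukavnikov \cite{Bez}, Dodd \cite{Dodd}, Bezrukavnikov--Riche \cite{BR22,BR24} and Losev \cite{Los}. We give a short proof, because we need the precise statement and because its key step, Theorem \ref{thm:vanish}, also produces the flattening functor.

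The geometric analogues of the functor $\GC$ and of its exactness are due to Gaitsgory \cite{Gai}; see \cite{CHS} for a motivic version. Wakimoto filtrations of central sheaves are due to Arkhipov and Bezrukavnikov \cite{AB}. The main input for Theorem \ref{thm:B} is Ginzburg's theorem on the isospectral commuting variety \cite{Gin}.

For Theorem \ref{thm:C} we adjoin a vector in $V$ and invert its last coordinate. This idea comes from Oblomkov and Rozansky \cite{OR}, who work with matrix factorizations. The closest earlier results are those of Mackaay, Miemietz and Vaz \cite{MMV}, who define flattening on the additive category $\DC$, and of Tolmachov \cite{Tol}, who partially categorifies it for monodromic sheaves. Central objects with Jucys--Murphy filtrations occur in the monodromic setting in \cite{BT,Tol}.

We work over $\C$ throughout. We check compatibility with geometric Satake only on objects, and we do not give diagrams for the morphisms that we construct.

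\subsection{Structure of the paper}

In \S\ref{sec:hecke} and \S\ref{sec:kernels} we set up the two monoidal categories. In \S\ref{sec:vanish} we prove the vanishing theorem, and in \S\ref{sec:embed} we deduce the embedding. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proven in \S\ref{sec:central}, \S\ref{sec:homs} and \S\ref{sec:flat}. The proof of Theorem \ref{thm:D} in \S\ref{sec:counter} can be read on its own.

\section{The extended Hecke category}\label{sec:hecke}

This section fixes notation. A subcategory \emph{generated} by some objects is the smallest strictly full triangulated subcategory containing all their grading shifts, unless we say otherwise. We often write tensor products by concatenation.

\subsection{Braid groups}

Fix $T\subset B\subset G$ with Lie algebras $\ft\subset\fb\subset\fg$, and let $\fn=[\fb,\fb]$. The roots of $B$ are positive. Let $\Lambda$ be the character lattice of $T$. We write $\nu\ge0$ if $\nu$ is a sum of positive roots, and we set $\hgt(\nu)=\langle\nu,2\rho^\vee\rangle$.

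Let $W_{\ext}=\Lambda\rtimes W_{\fin}$, with translations $t_\la$, simple reflections $S_{\fin}\subset S_{\aff}$ and length function $\ell$. Let $w_0$ be the longest element of $W_{\fin}$. For dominant $\la$ and $w\in W_{\fin}$ one has $\ell(wt_\la)=\ell(w)+\hgt(\la)$, and $\ell(t_\la w)=\hgt(\la)-\ell(w)$ if $\la$ is also regular.

Let $f_w\in\Br_{\ext}$ be the positive lift of $w$ to the extended braid group. A \emph{positive braid} is a product of such lifts. There is a homomorphism $\la\mapsto\theta_\la$ from $\Lambda$ to $\Br_{\ext}$ with $\theta_\la=f_{t_\la}$ for dominant $\la$. The group $\Br_{\ext}$ is presented by the finite braid group, this lattice, and the relations
\begin{equation}\label{eq:bernstein}
f_s\theta_\la=\theta_\la f_s\ \text{ if }\langle\la,\al^\vee\rangle=0,\qquad
\theta_\la=f_s\theta_{\la-\al}f_s\ \text{ if }\langle\la,\al^\vee\rangle=1,
\end{equation}
for simple roots $\al$ with reflection $s$; see \cite[\S 1.1]{BR12}. For $GL_n$, the braid $\theta_{\ep_i}$ is the braid $y_i$ of \cite{El}.

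\begin{lemma}\label{lem:braids}
\begin{enumerate}
\item For $s\in S_{\aff}$, the braid $f_s$ is conjugate to $f_{s'}$ for some $s'\in S_{\fin}$.
\item For $w\in W_{\ext}$ there are positive braids $\be,\be'$ and a weight $\nu$ with $\be f_w\be'=\theta_\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is well known. If $s\notin S_{\fin}$ is joined to a finite node by a simple edge, use the braid relation. Otherwise its component has type $\tilde A_1$ or $\tilde C_r$. Since the derived group is simply connected, an element of length zero then exchanges $s$ with the other end node.

(2) Multiply $w$ on both sides by finite simple reflections, increasing the length each time, until it becomes the longest element $w_0t_\la$ of its double coset. Here $\la$ is dominant. For $\eta$ regular dominant, $f_{t_\eta w_0}f_{w_0t_\la}=\theta_{\eta+\la}$.
\end{proof}

\subsection{Soergel bimodules and Rouquier complexes}

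Let $R=\C[\ft]$, with $\ft^*$ in degree $2$, and let $Q$ be its fraction field. The group $W_{\ext}$ acts on $R$ through $W_{\fin}$. Following Abe \cite{Abe}, let $\Bim$ be the monoidal category of graded $R$-bimodules $M$, free of finite rank on each side, equipped with a decomposition $Q\ot_RM=\bigoplus_{w\in W_{\ext}}M_w$ such that $mf=w(f)m$ on $M_w$. Morphisms preserve the decomposition. It contains the rank one objects $R_w$ and the objects $B_s=R\ot_{R^s}R(1)$.

A \emph{Bott--Samelson object} is a shifted product of objects $B_s$ and $R_\omega$, with $s\in S_{\aff}$ and $\ell(\omega)=0$. The category $\DC$ consists of the summands of sums of such objects, and its indecomposables are the $B_w(k)$. By \cite[\S 5]{Abe} it agrees with the Karoubi envelope of the diagrammatic category. For $GL_n$ it is the extended category of \cite{El} for the standard affine realization, with the sum $\delta$ of the simple roots set to zero.

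Each braid $\be$ has a Rouquier complex $F_\be$, built from the $R_\omega$ and from $F_s=(B_s\to\one(1))$ and its inverse. Write $F_w=F_{f_w}$ and $E_w=(F_{w\inv})\inv$. The \emph{Wakimoto complexes} are $W(\la)=F_{\theta_\la}$. Let $\Wak_0$ be their closure under extensions, with no shifts allowed. Its objects are those with a Wakimoto filtration \cite[\S 7.3]{El}.

A complex lies in $\HC^{\le0}$, respectively $\HC^{\ge0}$, if each summand $B_w(k)$ of its minimal complex is in homological degree at most $k$, respectively at least $k$. It is \emph{perverse} if it lies in both. We use the following facts.

\begin{itemize}
\item[(H1)] $\HOM(F_x,E_y)$ is $R$ if $x=y$, and is zero otherwise \cite{LW,ARV}.
\item[(H2)] The minimal complex of $F_w$ has $B_w$ in degree zero, and its other summands are of the form $B_x(k)$ in degree $k>0$, with $\ell(x)<\ell(w)$. The same holds for $E_w$ with $k<0$. Tensoring on either side with $F_s$ preserves $\HC^{\ge0}$, and tensoring with $E_s$ preserves $\HC^{\le0}$. Wakimoto complexes are perverse. See \cite[\S 6]{EW} and \cite[\S 4]{El}.
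\end{itemize}
By (H2), the $F_w$ generate $\HC$, and those with $w\in W_{\fin}$ generate $\HC_{\fin}$.

\subsection{Pseudocomplexes and monodromy}\label{ss:mono}

In \cite[\S 5]{El} one may also keep $\delta$ nonzero and work with pseudocomplexes, for which $d^2=\mu\delta$. Objects and morphisms lift along the reduction modulo $\delta$, so the homotopy category of pseudocomplexes is equivalent to $\HC$. Thus every $X\in\HC$ has a monodromy map $\mu\co X\to X(-2)[2]$. It commutes with all morphisms. It vanishes on Rouquier complexes, since they lift to honest complexes.

\section{Kernels on the Steinberg variety}\label{sec:kernels}

\subsection{Convolution}

Let $\tg=G\times_B\fb$ and $\St=\tg\times_\fg\tg$. Since $\dim\St=\dim\fg$, this is also the derived fiber product. Let $\Gm$ act so that linear functions on $\fg$ have degree $2$, and set
\[ \KC=D^b\mathrm{Coh}^{G\times\Gm}(\St). \]
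Convolution makes $\KC$ the homotopy category of a monoidal stable $\infty$-category \cite{BNP}. The unit $\one$ is the structure sheaf of the diagonal $\Delta\co\tg\to\St$. Smooth base change over $[\fg/G\times\Gm]$ is monoidal. The first projection and the map $\tg\to\ft$ give the left action of $R$ on morphism spaces.

A finite-dimensional $B$-module $M$ defines a vector bundle on $\tg$, corresponding to the equivariant module $M\ot\C[\fb]$ generated in degree zero. Let $\sL(M)$ be its direct image under $\Delta$, and write $\sL(\la)=\sL(\C_\la)$. The functor $\sL$ is monoidal. Left or right convolution with $\sL(M)$ is tensoring with the pullback of this bundle along the first or second projection. If $U\in\Rep G$, both pullbacks are $U\ot\OC$. The resulting isomorphisms
\begin{equation}\label{eq:half}
\sL(U)K\cong U\ot K\cong K\,\sL(U)
\end{equation}
are natural and compatible with both tensor products. They define a braided monoidal functor $\Rep G\to\ZC(\KC)$.

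\subsection{Kernels for braids}

Let $s\in S_{\fin}$, with minimal parabolic subgroup $P_s$. Put $\tg_s=G\times_{P_s}\mathrm{Lie}(P_s)$ and $Y_s=\tg\times_{\tg_s}\tg$. In the $\mathbb{P}^1$-bundle $\tg\times_{G/P_s}G/B$, the scheme $Y_s$ is a divisor with two components, the diagonal and a smooth variety $Z_s$. It is cut out by a degree $2$ section of a line bundle which restricts to the normal bundle on the diagonal. Hence the ideal of $Z_s$ in $Y_s$ is $\one(-2)$. Let $\sB_s=\OC_{Y_s}(1)$ and $\sE_s=\OC_{Z_s}(1)$, and let $\sF_s$ be the kernel of $\sB_s\to\one(1)$. We obtain distinguished triangles
\begin{equation}\label{eq:tri}
\sF_s\to\sB_s\to\one(1),\qquad\one(-1)\to\sB_s\to\sE_s.
\end{equation}

\begin{prop}[Bezrukavnikov--Riche]\label{prop:BR}
The objects $\sF_s$ and $\sE_s$ are mutually inverse. The assignment $f_s\mapsto\sF_s$, $\theta_\la\mapsto\sL(\la)$ extends to a homomorphism $\be\mapsto\sF_\be$ from $\Br_{\ext}$ to the isomorphism classes of invertible objects of $\KC$.
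\end{prop}

\begin{proof}
For semisimple $G$, the relations are checked for kernels on $\tg\times\tg$ in \cite[Theorem 1.3.2 and \S 1.5]{BR12}. That paper takes the roots of $B$ to be negative, so its generator $T_s$ is our $\sE_s$, and its relations become \eqref{eq:bernstein}. Each relation says that some word is isomorphic to $\one$. Direct image from $\St$ to $\tg\times\tg$ is monoidal, exact, and fully faithful on sheaves, so the relations hold in $\KC$. For reductive $G$ they therefore hold up to a character of $G$. This character is trivial, because the center of $G$ acts trivially on each relator.
\end{proof}

Define $\sF_w$ and $\sE_w$ as in $\HC$. For $s\in S_{\aff}\setminus S_{\fin}$, write $f_s=\gamma f_{s'}\gamma\inv$ using Lemma \ref{lem:braids}, and set $\sB_s=\sF_\gamma\sB_{s'}\sF_\gamma\inv$. Then \eqref{eq:tri} holds for all $s\in S_{\aff}$. In particular, each of $\sF_s$ and $\sE_s$ lies in the subcategory generated by the other and $\one$.

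Let $\KC_{\fin}$ be the subcategory generated by the finite braids. It is monoidal. By the previous paragraph it is already generated by the $\sE_w$ with $w\in W_{\fin}$.

\section{A vanishing theorem}\label{sec:vanish}

We study the functor $\tr(K)=\HOM(\one,K)$ on $\KC$. If $X$ is invertible, then
\begin{equation}\label{eq:trace}
\tr(XK)\cong\HOM(X\inv,K)\cong\tr(KX).
\end{equation}
The plan is to prove a crude bound on the weights $\nu$ with $\tr(\sL(\nu)K)\ne0$, and then to sharpen it using \eqref{eq:trace}.

\subsection{A crude bound}

\begin{lemma}\label{lem:crude}
\begin{enumerate}
\item For each $K\in\KC$, one has $\tr(\sL(\nu)K)=0$ when $\hgt(\nu)$ is sufficiently negative.
\item One has $\tr(\sL(\nu))=0$ unless $\nu\ge0$, and $\tr(\one)=R$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $K$ is a sheaf. Write $\St=G\times_BY$, where $Y=\fb\times_\fg\tg\subset\fb\times G/B$. The diagonal corresponds to $\fb\times\{B\}$. Let $M^i=\Ext^i_Y(\OC_\fb,K)$, a rational $B$-module. There is a spectral sequence
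\[ H^j(B,M^i\ot\C_\nu)\Rightarrow\tr(\sL(\nu)K). \]
The group $H^j(B,M)$ is a subquotient of $\Hom_T(\bigwedge^j\fn,M)$. So it is enough to bound the weights of $M^i$ from above.

The sheaves $\mathcal{E}xt^i_Y(\OC_\fb,K)$ are supported on $\fb\times\{B\}$. We may therefore compute $M^i$ on the $T$-stable affine open set $\fb\times U^-$, where $U^-\subset G/B$ is the big cell around $B$. Let $P=\C[\fb\times U^-]$, and let $P'$ be its quotient defining $Y$. The equations of $Y$ form a regular sequence, span the $T$-module $(\fg/\fb)^*$, and vanish on $\fb\times\{B\}$. Hence $\Tor_q^P(P',\C[\fb])=\C[\fb]\ot\bigwedge^q(\fg/\fb)^*$. Change of rings gives a $T$-equivariant spectral sequence
\[ E_2^{i,q}=M^i\ot{\textstyle\bigwedge^q}(\fg/\fb)\Rightarrow\Ext_P^{i+q}(\C[\fb],K). \]
The weights of $\fg/\fb$ are negative. Looking at $E_2^{i,0}$, we see that each weight of $M^i$ is either a weight of $\Ext^i_P(\C[\fb],K)$, or is strictly smaller than a weight of $M^{i'}$ with $i'<i$.

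Now $\Ext^\bullet_P(\C[\fb],K)$ is finitely generated over $\C[\fb]$, whose weights are $\le0$. So the heights of the weights of all the $M^i$ are uniformly bounded above, which proves (1). For $K=\one$ we have $\Ext^i_P(\C[\fb],\C[\fb])=\C[\fb]\ot\bigwedge^i(\fg/\fb)$. Thus the weights of $M^i$ are $\le0$, and are $<0$ for $i>0$. Since $M^0=\C[\fb]$ and $\C[\fb]^B=R$, this proves (2).
\end{proof}

\subsection{Moving line bundles past finite braids}

For $\Sigma\subset\Lambda$, let $\CC(\Sigma)$ be the subcategory generated by the objects $\sL(\eta)X$ with $\eta\in\Sigma$ and $X\in\KC_{\fin}$. Call $\Sigma$ \emph{saturated} if, for each $\eta\in\Sigma$ and each simple root $\al$, it contains the $\al$-string from $\eta$ to $s_\al\eta$.

\begin{lemma}\label{lem:strings}
\begin{enumerate}
\item If $\Sigma$ is saturated, then $\CC(\Sigma)$ is stable under left convolution by $\KC_{\fin}$.
\item If $\la$ is regular dominant and $1\ne w\in W_{\fin}$, then $\sE_w\sL(\la)\in\CC(\{\eta\mid\eta<\la\})$.
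\end{enumerate}
\end{lemma}

\begin{proof}
Fix a simple root $\al$ with reflection $s$, and a weight $\varpi$ with $\langle\varpi,\al^\vee\rangle=1$. Let $m=\langle\eta,\al^\vee\rangle$. We claim that
\begin{equation}\label{eq:string}
\sE_s\sL(\eta)\in\CC(\{\eta-\al,\dots,\eta-m\al\})\qquad\text{if }m>0.
\end{equation}
By \eqref{eq:bernstein}, $\sE_s\sL(\eta)\cong\sL(\varpi-\al)\sF_s\sL(\eta-\varpi)$. If $m=1$, the last two factors commute and we are done. If $m>1$, use that $\sF_s$ lies in the subcategory generated by $\one$ and $\sE_s$, and induct on $m$. In the same way, $\sF_s\sL(-\varpi)\cong\sL(\al-\varpi)\sE_s$ gives $\sF_s\sL(\eta)\in\CC(\{\eta+\al,\dots,s\eta\})$ if $m<0$. If $m=0$, then $\sF_s$ commutes with $\sL(\eta)$. This proves (1).

For (2), let $\Sigma$ consist of the weights which are congruent to $\la$ modulo roots, lie in the convex hull of $W_{\fin}\la$, and are not vertices of it. This set is saturated. If $sw>w$, then $\langle w\la,\al^\vee\rangle>0$. So (1) and \eqref{eq:string} show by induction on $\ell(w)$ that $\sE_w\sL(\la)\in\CC(\Sigma\cup\{w\la\})$. For $w\ne1$, all these weights are $<\la$.
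\end{proof}

\subsection{The sharp bound}

\begin{thm}\label{thm:vanish}
If $\nu\not\ge0$, then $\tr(\sL(\nu)X)=0$ for all $X\in\KC_{\fin}$. If $1\ne w\in W_{\fin}$, then $\tr(\sE_w)=0$.
\end{thm}

\begin{proof}
Call $(\nu,w)\in\Lambda\times W_{\fin}$ \emph{bad} if $\tr(\sL(\nu)\sE_w)\ne0$, and either $\nu\not\ge0$, or $\nu=0$ and $w\ne1$. If bad pairs exist, Lemma \ref{lem:crude}(1) lets us choose one with $\hgt(\nu)$ minimal. By Lemma \ref{lem:crude}(2), $w\ne1$. For regular dominant $\la$, \eqref{eq:trace} gives
\[ \tr(\sL(\nu)\sE_w)\cong\tr\big(\sL(\nu-\la)\,\sE_w\sL(\la)\big). \]
By Lemma \ref{lem:strings}(2), it follows that $\tr(\sL(\nu')\sE_{w'})\ne0$ for some $\nu'<\nu$ and some $w'\in W_{\fin}$. If $\nu'\ge0$ then $\nu>0$, which is excluded. So $(\nu',w')$ is bad, contradicting minimality.
\end{proof}

\begin{cor}\label{cor:orth}
For $x,y\in W_{\ext}$, the space $\HOM(\sF_x,\sE_y)$ is $R$ if $x=y$, and is zero otherwise.
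\end{cor}

\begin{proof}
First let $x=1$. If $y\in W_{\fin}$, apply Theorem \ref{thm:vanish} and Lemma \ref{lem:crude}(2). Otherwise $y\in W_{\fin}t_\nu W_{\fin}$ with $\nu$ antidominant and nonzero, so $\nu\not\ge0$. Since $\sE_{t_\nu}=\sL(\nu)$, we have $\sE_y\cong\sF_\gamma\sL(\nu)\sF_{\gamma'}$ for finite braids $\gamma,\gamma'$. Then $\tr(\sE_y)\cong\tr(\sL(\nu)\sF_{\gamma'\gamma})=0$. The case $\ell(x)=0$ follows by right convolution with $\sF_x\inv$.

Now let $x=x's>x'$, and induct on $\ell(x)$. We have $\HOM(\sF_x,\sE_y)\cong\HOM(\sF_{x'},\sE_y\sE_s)$. It is enough to identify this with $\HOM(\sF_{x'},\sE_{ys})$. If $ys>y$, then $\sE_y\sE_s=\sE_{ys}$. If $ys<y$, then $y\ne x'$, so $\HOM(\sF_{x'},\sE_y)=0$. By \eqref{eq:tri}, the functor $\HOM(\sF_{x'},-)$ then takes the same value on $\sE_y\sE_s$, on $\sE_y\sB_s$, and on $\sE_y\sF_s=\sE_{ys}$.
\end{proof}

\section{From Soergel bimodules to kernels}\label{sec:embed}

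\subsection{Restriction to the Kostant slice}

We recall a construction from \cite{Dodd} and \cite[\S 2]{BR22}. The Kostant slice, with its usual $\Gm$-action twisted by $2\rho^\vee$, maps smoothly to $[\fg/G\times\Gm]$. The base changes of $\tg$, $\tg_s$ and $\St$ are $\ft$, $\ft/s$ and $\ft\times_{\ft/W_{\fin}}\ft$. So restriction is a monoidal functor from $\KC$ to complexes of graded $R$-bimodules, and it is exact on sheaves. Let $\KC^\circ$ be the full monoidal subcategory of objects which restrict to a bimodule in degree zero, free on both sides.

Over the regular semisimple locus, $[\St^{\rs}/G]$ is a disjoint union of copies of $[\ft^{\mathrm{reg}}/T]$. The copy indexed by $w\in W_{\fin}$ consists of the points $(x,B,wB)$. Give the weight $\la$ part on this copy the degree $t_\la w$. Convolution multiplies these degrees. We obtain a monoidal functor
\[ \kappa\co\KC^\circ\to\Bim. \]

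For $s\in S_{\fin}$ we have $\kappa(\sB_s)=B_s$, and hence $\kappa(\sF_s)\cong R_s(-1)$. Also $\kappa(\sL(\la))\cong R_{t_\la}(a(\la))$ for an additive function $a$ which vanishes on characters of $G$. By \eqref{eq:bernstein}, $a(\al)=-2$ for each simple root, so $a=-\hgt$. Checking on the generators $f_s$ and $\theta_\la$, it follows that $\kappa(\sF_w)\cong R_w(-\ell(w))$ for all $w\in W_{\ext}$. In particular $\kappa(\sF_\omega)\cong R_\omega$ when $\ell(\omega)=0$. By conjugation, $\kappa(\sB_s)\cong B_s$ for all $s\in S_{\aff}$.

\subsection{The embedding}

\begin{thm}\label{thm:Phi}
There is a fully faithful, exact, monoidal functor $\Phi\co\HC\to\KC$, commuting with grading shifts, such that $\Phi(B_s)\cong\sB_s$ and $\Phi(F_\be)\cong\sF_\be$ for all $s\in S_{\aff}$ and $\be\in\Br_{\ext}$.
\end{thm}

\begin{proof}
Let $X$ and $X'$ be shifted products of objects $\sB_s$ and $\sF_\omega$. By \eqref{eq:tri}, $\sF_x\sB_s$ is an extension of $\sF_{xs}$ and $\sF_x(\pm1)$, and $\sE_y\sB_s$ is an extension of $\sE_{ys}$ and $\sE_y(\pm1)$. So $X$ is an iterated extension of objects $\sF_x(k)$, and $X'$ of objects $\sE_y(k)$, with no homological shifts. By Corollary \ref{cor:orth}, $\HOM(X,X')$ is concentrated in homological degree zero and is free over $R$. The same triangles exist in $\HC$. By (H1), the space $\HOM(\kappa X,\kappa X')$ in $\DC$ therefore has the same graded rank.

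Suppose that $g\co X\to X'(k)$ has $\kappa(g)=0$. The slice meets every regular semisimple orbit, so $X$ and $X'$ are sheaves on $\St^{\rs}$ and $g$ vanishes there. Restriction to $\St^{\rs}$ inverts the product of the roots in $R$, so $g$ is torsion, and hence zero. Thus $\kappa$ is injective on $\HOM(X,X')$. By the equality of graded ranks it is bijective.

Let $\AC\subset\KC$ consist of the summands of sums of such products. We have shown that $\kappa\co\AC\to\DC$ is a monoidal equivalence, and that $\Hom(X,X'[c])=0$ for $X,X'\in\AC$ and $c\ne0$. So $\AC$ is an ordinary monoidal category, even as a subcategory of the stable $\infty$-category underlying $\KC$. Bounded complexes form the free stable monoidal $\infty$-category on an additive, idempotent complete monoidal category \cite[\S 3.4]{LMGRSW}. Hence the inverse of $\kappa$ extends to an exact monoidal functor $\Phi$. It is fully faithful on shifts of objects of $\DC$, and so on all of $\HC$.

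Finally, $\Hom(B_s,\one(1))$ is one-dimensional. The map $\sB_s\to\one(1)$ in \eqref{eq:tri} is nonzero, since $\sF_s$ is invertible and thus indecomposable. So $\Phi(F_s)\cong\sF_s$. The statement for all braids follows.
\end{proof}

\section{The central complexes}\label{sec:central}

\subsection{Wakimoto filtrations}

A $B$-module $M$ is an iterated extension of characters, and $\sL(\la)\cong\Phi(W(\la))$. So $\sL(M)$ lies in the essential image of $\Phi$. Define $\GC(M)=\Phi\inv(\sL(M))$.

\begin{prop}\label{prop:wak}
The functor $\GC\co\Rep B\to\Wak_0$ is a monoidal equivalence. Every extension of $\GC(M')$ by $\GC(M)$ is isomorphic to $\GC$ of an extension of $M'$ by $M$.
\end{prop}

\begin{proof}
A morphism $\sL(M)\to\sL(M')$ is a degree zero equivariant map $M\ot\C[\fb]\to M'\ot\C[\fb]$, that is, a $B$-map $M\to M'$. So $\GC$ is fully faithful.

An extension $K$ of $\sL(M')$ by $\sL(M)$ is a sheaf with no $R$-torsion, supported on the diagonal. The diagonal is open and closed in $\St^{\rs}$, so its ideal kills $K$ over $\St^{\rs}$, and hence kills $K$. Thus $K$ corresponds to a $B\times\Gm$-equivariant $\C[\fb]$-module. Its degree zero part $M''$ is an extension of $M'$ by $M$, and $\sL(M'')\to K$ is an isomorphism by the five lemma.
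\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}, parts (1) and (2)]
Restrict $\GC$ to $\Rep G$. Since $\Phi$ is monoidal and fully faithful, \eqref{eq:half} makes it a braided monoidal functor to $\ZC(\HC)$. Restriction from $\Rep G$ to $\Rep B$ is fully faithful. This gives (1) and the first half of (2).

Suppose that $X=\GC(M)$ commutes with $B_s$. Then the two pullbacks to $Y_s$ of the bundle defined by $M$ are isomorphic. Restrict them to $\{0\}\times\{B\}\times P_s/B$. One becomes trivial and the other becomes $P_s\times_BM$. So evaluation is an isomorphism $H^0(P_s/B,P_s\times_BM)\to M$, and $M$ extends to $P_s$. A $B$-module which extends to every minimal parabolic subgroup extends to $G$ \cite{CPS}.
\end{proof}

\subsection{The standard representation}

Let $G=GL_n$, and let $\omega$ be the rotation. Recall from \cite[\S 8.3]{El} that the term of $\VC$ in degree $k$ is $\bigoplus_XR_\omega B_X(k)$. The sum is over the subsets $X\subsetneq S_{\aff}$ for which $n-1-|k|-|X|$ is even and nonnegative, and the $B_X$ are pairwise distinct self-dual indecomposables. The differential has a nonzero component, a signed dot, whenever the two subsets differ by one element. By \cite[\S 8.7]{El}, $\VC$ is filtered by $W(\ep_1),\dots,W(\ep_n)$.

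\begin{proof}[Proof of Theorem \ref{thm:A}, part (4)]
A degree zero chain endomorphism of $\VC$ acts on each summand by a scalar, and two scalars agree when the summands are joined by a dot. Removing elements joins every summand to a copy of $X=\emptyset$, and consecutive copies of $\emptyset$ are joined through a singleton. So $\VC$ is indecomposable, as in \cite[\S 7.2]{El}.

By Proposition \ref{prop:wak}, $\VC\cong\GC(M)$ for an indecomposable $B$-module $M$ with weights $\ep_1,\dots,\ep_n$. The simple root vectors $e_i$ generate $\fn$. If $e_i$ killed $M_{\ep_{i+1}}$, then $M$ would split as $\bigoplus_{j\le i}M_{\ep_j}\oplus\bigoplus_{j>i}M_{\ep_j}$. So each $e_i\co M_{\ep_{i+1}}\to M_{\ep_i}$ is nonzero, and $M\cong V$.
\end{proof}

\begin{remark}
This does not use the computations of \cite[\S\S 9--14]{El}. They do show that $\Hom(B_s\VC,\VC B_s)$ is one-dimensional, and naturality for the dot fixes the scalar. So our central structure agrees with the one given there on each $B_s$, and agrees up to a scalar on $R_\omega$.
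\end{remark}

\subsection{Preserving perversity}

\begin{proof}[Proof of Theorem \ref{thm:A}, part (3)]
Let $Z=\GC(U)$. Each $ZW(\nu)$ lies in $\Wak_0$, so it is perverse. With the notation of Lemma \ref{lem:braids}(2), centrality gives
\begin{equation}\label{eq:sandwich}
ZF_w\cong F_\be\inv\big(ZW(\nu)\big)F_{\be'}\inv,\qquad ZE_{w\inv}\cong F_{\be'}\big(ZW(-\nu)\big)F_\be.
\end{equation}
By (H2), $ZF_w\in\HC^{\le0}$ and $ZE_w\in\HC^{\ge0}$ for all $w$.

We show that $ZB_w$ is perverse by induction on $\ell(w)$. By (H2) there is a triangle $F_w\to B_w\to C[1]$, where $C$ is an iterated extension of objects $B_x(k)[-k]$ with $\ell(x)<\ell(w)$. By induction $ZC$ is perverse, so $ZB_w\in\HC^{\le0}$. The dual triangle $C'[-1]\to B_w\to E_w$ gives $ZB_w\in\HC^{\ge0}$. Every perverse complex is an iterated extension of objects $B_w(k)[-k]$, so $Z$ preserves perversity.

If a perverse complex contains $B_x(k)$ with multiplicity $m_{x,k}$, its class in the Hecke algebra is $\sum m_{x,k}(-v)^kb_x$, where $b_x$ is the Kazhdan--Lusztig basis. So the class determines the terms. For $U$ irreducible of highest weight $\la$, Lusztig \cite[\S 8]{Lus} proved that $\big(\sum_\nu\dim U_\nu\,\theta_\nu\big)b_{w_0}=b_{w_0t_\la}$. Hence $ZB_{w_0}\cong B_{w_0t_\la}$.
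\end{proof}

The same device proves the stronger vanishing conjectured in \cite[\S 7.9]{El}.

\begin{prop}
For $U,U'\in\Rep G$, $N,N'\in\DC$ and $c<0$, one has
\[ \Hom(N\GC(U),\GC(U')N'[c])=0. \]
\end{prop}

\begin{proof}
By duality and centrality we may take $N=\one$ and $U$ trivial. The object $N'$ is a summand of an iterated extension of objects $E_w(k)$, so we may replace it by $E_w(k)$. By \eqref{eq:sandwich}, \eqref{eq:trace} and the Wakimoto filtration, it is enough to treat $\HOM(\one,W(\eta)F_\gamma)$ for a positive braid $\gamma$. Write $\eta=\la'-\la$ with $\la,\la'$ dominant. The space becomes $\HOM(F_{t_\la},F_{t_{\la'}}F_\gamma)$, whose target is a complex in nonnegative degrees. By (H1), $\HOM(F_x,N'')$ is concentrated in homological degree zero for every $N''\in\DC$. The result follows.
\end{proof}

\section{Morphisms between central complexes}\label{sec:homs}

\subsection{Ginzburg's theorem}

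Let $\RC'$ be the Koszul complex of the commutator map $\fb\times\fb\to\fn$, $(x,y)\mapsto[x,y]$. It is a $B$-equivariant complex $\bigwedge^\bullet\fn^*\ot\C[\fb\times\fb]$, with $\bigwedge^i$ in cohomological degree $-i$. It is bigraded by degree in $x$ and $y$, with the odd generators in bidegree $(1,1)$. We regard it as a complex of vector bundles on $G/B$.

We use the following results from \cite{Gin}; see Theorems 1.3.3 and 1.3.4 there, and the DG resolution described in \S 1.4.
\begin{itemize}
\item The variety $\fX$ is irreducible and Cohen--Macaulay, of dimension $\dim\fg+\dim\ft$.
\item $R\Gamma(G/B,\RC')$ is concentrated in degree zero. It is isomorphic to $\C[\fX]$, compatibly with $G$, the bigrading, and the action of $\C[\ft\times\ft]$.
\end{itemize}
Let $\RC$ be the analogous Koszul complex for $\fb\times\fn\to\fn$.

\begin{lemma}\label{lem:koszul}
$R\Gamma(G/B,\RC)$ is concentrated in degree zero, and is isomorphic to $A$.
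\end{lemma}

\begin{proof}
The complex $\RC$ is the derived fiber of $\RC'$ at $\bar y=0$. So it is enough to see that the coordinates of $\bar y$ form a regular sequence on $\fX$. Their zero set is finite over the set of commuting pairs $(x,y)$ with $y$ nilpotent. There are finitely many nilpotent orbits, and each contributes a piece of dimension $\dim\fg$. So the zero set has codimension $\dim\ft$, and $\fX$ is Cohen--Macaulay.
\end{proof}

\subsection{The computation}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Let $M=U^*\ot U'$. By duality, Theorem \ref{thm:Phi} and adjunction, we must compute
\[ \tr(\sL(M))=\Ext^\bullet_{\tg}(\Delta^*\Delta_*\OC,M\ot\OC)^G. \]
Since $\St$ is the derived fiber product, $\Delta^*\Delta_*\OC$ is the Hochschild complex of $\tg$ relative to $\fg$. It carries the Hochschild--Kostant--Rosenberg filtration \cite[\S 2.2]{BMS}. This is a functorial, hence equivariant, descending filtration. Its $p$-th step lies in degrees $\le-p$, and its $p$-th graded piece is $(\bigwedge^p\mathbb{L})[p]$, where $\mathbb{L}$ is the relative cotangent complex. We get a convergent spectral sequence whose first page consists of the groups
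\begin{equation}\label{eq:E1}
H^\bullet\big(\tg,\Sym^p(\mathbb{L}^\vee[-1])\ot M\big)^G,\qquad p\ge0.
\end{equation}

The complex $\mathbb{L}^\vee$ is the differential of $\tg\to\fg$, placed in degrees $0$ and $1$. At $x\in\fb$ it is the map $(\fg\oplus\fb)/\fb\to\fg$, $(\xi,z)\mapsto[\xi,x]+z$. Cancelling the copy of $\fb$ on both sides leaves
\[ \fg/\fb\ot\C[\fb]\longrightarrow\fg/\fb\ot\C[\fb](2),\qquad\xi\mapsto[\xi,x]. \]
Identify $\fg/\fb$ with $\fn^*$ by an invariant form. The map then sends $\xi$ to the function $(x,y)\mapsto\langle\xi,[x,y]\rangle$ on $\fb\times\fn$. Therefore $\Sym^p(\mathbb{L}^\vee[-1])$ is the complex
\[ \bigoplus_{i+j=p}{\textstyle\bigwedge^i}\fn^*\ot\Sym^j\fn^*\ot\C[\fb](2j), \]
with the $(i,j)$ term in degree $i+2j=2p-i$, and with the Koszul differential. In other words it is $\RC_p(2p)[-2p]$, where $\RC_p$ is the part of $\RC$ of degree $p$ in $y$, graded by twice the degree in $x$.

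By Lemma \ref{lem:koszul}, the group \eqref{eq:E1} is concentrated in homological degree $2p$. Its part of internal degree $2d-2p$ is $(A_{d,p}\ot M)^G$. All terms are in even degrees, so the spectral sequence degenerates. Each homological degree receives a contribution from at most one $p$.
\end{proof}

\begin{example}
For $G=GL_2$, the identity and the traceless parts of $x$ and $y$ give elements of $\Hom_G(V,A\ot V)$ of bidegrees $(0,0)$, $(1,0)$ and $(0,1)$. They correspond to endomorphisms of $\VC$ of degrees $0$, $(2)$ and $(-2)[2]$. The relation $\al(\bar x)\,y=\al(\bar y)\,x$ between the traceless parts shows that $\al$ kills the last one. This matches the direct computation in \cite[\S A.8]{El}.
\end{example}

\section{Flattening}\label{sec:flat}

Now $G=GL_n$ and $B$ is upper triangular. Let $V_i\subset V$ be the $B$-submodule of dimension $i$, so that $V/V_{n-1}=\C_{\ep_n}$. The homomorphism $\flat$ is the identity on finite braids and sends $y_n$ to $1$. We will force $\sL(\ep_n)$ to become isomorphic to $\one$, and check that this does not change $\KC_{\fin}$.

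\subsection{Adding a vector}

Let $\KC^{\fr}=D^b\mathrm{Coh}^{G\times\Gm}(\St\times V)$, where $\Gm$ acts trivially on $V$, with convolution relative to $\fg\times V$. Pullback $j\co\KC\to\KC^{\fr}$ is monoidal, and \eqref{eq:half} holds in $\KC^{\fr}$ as well. By the projection formula,
\begin{equation}\label{eq:framed}
\HOM(jX,jY)=\bigoplus_{d\ge0}\HOM(X,Y\ot\Sym^dV^*).
\end{equation}
The center of $G$ acts trivially on $\KC_{\fin}$. So for $X,Y\in\KC_{\fin}$ only $d=0$ contributes, and $j$ is fully faithful on $\KC_{\fin}$. We drop $j$ from the notation for objects.

The tautological vector is a morphism $v\co\one\to\sL(V)$ in $\KC^{\fr}$. Let $v_n\co\one\to\sL(\ep_n)$ be its projection, and let $C=\Cone(v_n)$.

Let $\Br^+$ be the monoid generated by the finite braids and $y_n$. It contains every $y_i$. Let $\PC\subset\KC^{\fr}$ be the monoidal subcategory generated by the $\sF_\be$ with $\be\in\Br^+$. Let $\IC\subset\PC$ be the subcategory generated by the objects $\sF_\be C\sF_{\be'}$ with $\be,\be'\in\Br^+$. It is a two-sided ideal, so the Verdier quotient $\PC/\IC$ is monoidal.

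\begin{lemma}\label{lem:key}
If $X\in\KC_{\fin}$ and $Y\in\IC$, then $\HOM(X,Y)=0$ in $\KC^{\fr}$.
\end{lemma}

\begin{proof}
We may take $X=\sF_\gamma$ for a finite braid $\gamma$, and $Y=\sF_\be C\sF_{\be'}$. By invertibility,
\[ \HOM(X,Y)\cong\HOM(\one,C\sF_{\be''}),\qquad\be''=\be'\gamma\inv\be\in\Br^+. \]
The set $\N^n\subset\Lambda$ is saturated and stable under adding $\ep_n$. So $\sF_{\be''}\in\CC(\N^n)$ by Lemma \ref{lem:strings}(1). It is therefore enough to treat $\HOM(\one,C\sL(\eta)X')$ with $\eta\in\N^n$ and $X'\in\KC_{\fin}$.

The map $v_n$ is injective, and its zero locus is the subbundle $V_{n-1}$ of $V$. Pushing forward along $V$, the space in question becomes
\[ \bigoplus_{d\ge0}\tr\big(\sL(\C_{\ep_n+\eta}\ot\Sym^dV_{n-1}^*)\,X'\big). \]
Every weight $\nu$ of these $B$-modules has last coordinate at least $1$. A sum of positive roots has last coordinate at most $0$. So $\nu\not\ge0$, and Theorem \ref{thm:vanish} finishes the proof.
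\end{proof}

\subsection{The functor}

\begin{proof}[Construction of $\flat$]
By Lemma \ref{lem:key}, morphisms from an object of $\KC_{\fin}$ are the same in $\PC$ and in $\PC/\IC$. So $\KC_{\fin}\to\PC/\IC$ is fully faithful. In the quotient $v_n$ is an isomorphism, so $\sF_\be\cong\sF_{\flat(\be)}$ for $\be\in\Br^+$. Hence $\KC_{\fin}\to\PC/\IC$ is a monoidal equivalence.

It remains to invert $D=\sL(\det)$. This object is central, and tensoring with it preserves $\PC$ and $\IC$. Form the increasing unions
\[ \PC_\infty=\bigcup_{N\ge0}D^{-N}\PC,\qquad\IC_\infty=\bigcup_{N\ge0}D^{-N}\IC. \]
Then $\PC_\infty$ is monoidal and $\IC_\infty$ is a two-sided ideal in it. Every braid lies in $\Br^+$ after multiplication by a power of $\theta_{\det}=y_1\cdots y_n$, so $\PC_\infty$ contains $j\Phi(\HC)$.

The quotient $\PC_\infty/\IC_\infty$ is the filtered colimit of the categories $D^{-N}\PC/D^{-N}\IC$. Each of them is equivalent to $\PC/\IC$, and the transition functors are given by tensoring with $D$. These are equivalences, since $D$ is isomorphic to a finite braid in $\PC/\IC$. Thus
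\[ \HC_{\fin}\xrightarrow{\ \Phi\ }\KC_{\fin}\longrightarrow\PC_\infty/\IC_\infty \]
is an exact monoidal equivalence. Let $\flat$ be the composite of $\HC\to\PC_\infty/\IC_\infty$ with its inverse. It restricts to the identity of $\HC_{\fin}$, and $\flat(F_\be)\cong F_{\flat(\be)}$ because this holds for finite braids and for $y_n$.
\end{proof}

\begin{remark}
The restriction of $\flat$ to $\DC$ is the additive flattening functor discussed in \cite{El,EH}. Indeed, $\DC$ is generated by finite Soergel bimodules, $R_\omega^{\pm1}$, and the isomorphisms $R_\omega B_iR_\omega\inv\cong B_{i+1}$. The image of each isomorphism is unique up to a scalar, which is fixed by compatibility with the dot.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:C}, parts (1) and (2)]
The isomorphisms \eqref{eq:half} are natural on $\PC_\infty$, so they descend to the quotient. This proves (1).

Let $\EC_k=\flat\GC(V/V_{n-k})$, so that $\EC_n\cong\EC$. There are distinguished triangles $J_{n-k+1}\to\EC_k\to\EC_{k-1}$. The element $x\in\fb$ defines a degree $2$ endomorphism of each $\sL(M)$, natural in $M$, which acts on $\sL(\ep_i)$ by $x_i$. Let $\chi$ be its flattening. Let $\mu$ be the flattening of the monodromy of \S\ref{ss:mono}. The monodromy commutes with all morphisms in $\HC$ and vanishes on $W(\ep_i)$, so $\mu$ has the stated properties.
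\end{proof}

\subsection{The Hilbert scheme}

\begin{proof}[Proof of Theorem \ref{thm:C}, part (3)]
We may assume that $U$ is homogeneous of degree $m$. Its weights lie in $\N^n$, so $\sL(U)\in\PC$. By Lemma \ref{lem:key} and \eqref{eq:framed},
\begin{equation}\label{eq:flathom}
\HOM(\one,\flat\GC(U))\cong\HOM(\GC(\Sym^mV),\GC(U)).
\end{equation}
By Theorem \ref{thm:B}, this is $(\C[\fX\times V]\ot U)^G/(\bar y_1,\dots,\bar y_n)$, with the stated gradings.

Let $O\subset\fX\times V$ be the open set where $v$ is a cyclic vector for $(x,y)$. Since $\IHilb_n$ is normal \cite{Hai}, we have $O/G=\IHilb_n$. Sections of $U(\TC)$ are the $G$-equivariant maps $O\to U$. We must show that such a map extends to $\fX\times V$.

Let $O'$ be the open set where the points $(\bar x_i,\bar y_i)$ are distinct. On $O'$ we may conjugate $x$ and $y$ to be diagonal, and then $v$ is cyclic exactly when all its coordinates are nonzero. By $T$-equivariance, the weight $\eta$ component of the map is the monomial $v^\eta$ times a regular function of $(\bar x,\bar y)$. Since $\eta\in\N^n$, the map extends over $O'$.

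By normality, it remains to see that no divisor lies in the complement of $O\cup O'$. Such a divisor would have the form $D'\times V$, where $D'\subset\fX$ is a divisor along which there is no cyclic vector. Consider the commuting pairs with $x$ in a fixed Jordan class, with Levi subalgebra $\mathfrak{l}$. They form an irreducible set whose codimension is the semisimple rank of $\mathfrak{l}$. If this rank is at most $1$, then either $x$ is regular, or $x$ is semisimple and a generic $y\in\mathfrak{l}$ is regular. In both cases the generic pair has a cyclic vector. So there is no such $D'$.
\end{proof}

\begin{remark}
For $U=V$, the isomorphism \eqref{eq:flathom} sends an endomorphism $g$ of $\VC$ to $\flat(g)\circ v$. So $\flat$ is injective on $\HOM(\VC,\VC)$. In particular $\mu^{n-1}\ne0$ on $\EC$, since this holds on $\VC$ by \cite[\S 8.5]{El}.
\end{remark}

\section{The Jucys--Murphy subcategory is not commutative}\label{sec:counter}

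\begin{proof}[Proof of Theorem \ref{thm:D}]
Let $\mathcal{J}$ be the subcategory in the statement. Let $s=s_1$ and $\al=x_1-x_2$, so that $\FT_2=F_s^2$. Write $\al^l$ and $\al^r$ for left and right multiplication by $\al$ on $B_s$, and put $\zeta=\al^l-\al^r$. The minimal complex of the full twist is
\[ F_s^2\simeq\big(B_s(-1)\xrightarrow{\ \zeta\ }B_s(1)\longrightarrow\one(2)\big). \]
Removing the last term shows that $\mathcal{J}$ contains the cone of $\zeta\co B_s(-1)\to B_s(1)$. By the octahedral axiom it also contains
\[ Y=\Cone\big(\zeta^2\co B_s(-3)\to B_s(1)\big). \]
It contains $K=\Cone(\al\co\one(-2)\to\one)$ as well.

Since $\al^2$ is $s$-invariant, $\zeta^2=2\al^l\zeta=-2\al^r\zeta$. Hence the degree zero cohomology bimodules are
\[ H^0(K\ot Y)\cong(B_s/\al B_s)(1),\qquad H^0(Y\ot K)\cong(B_s/B_s\al)(1). \]
Left multiplication by $\al$ is zero on the first. It is nonzero on the second, because $1\ot1$ and $\al\ot1$ form a basis of $B_s$ as a right $R$-module. So $K\ot Y\not\cong Y\ot K$.

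Suppose that $\iota^*$ existed. The images of the perfect complexes would form a full triangulated subcategory containing the even shifts of $\one$ and $\FT_2$, and hence containing $K$ and $Y$. Perfect complexes commute under tensor product, so $K\ot Y$ would be isomorphic to $Y\ot K$. This is a contradiction.
\end{proof}

\begin{remark}
The complexes $\flat\GC(U)$ are central, and the $J_i$ commute with each other. Commutativity is lost when one takes cones of arbitrary morphisms between them. A corrected form of \cite[Conjecture 1.1]{GNR} must therefore change the tensor product on the geometric side, or give up monoidality or fullness. We do not construct such a replacement here.
\end{remark}

\end{document}
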